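\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}
\def\P{\mathbb{P}}\def\O{\mathcal{O}}\def\M{\mathcal{M}}
\def\Disc{{\rm Disc}}\def\GL{{\rm GL}}\def\SL{{\rm SL}}
\def\Spec{{\rm Spec}\,}\def\Ht{{\rm Ht}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathop{\prod\nolimits^{*}}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Quartic fields and change of base]{Almost all quartic fields remain non-monogenic after every small change of base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all but $O(X^{1-\delta})$ quartic fields $K$ with $|\Disc(K)|\le X$, the ring $\O_K\otimes\O_F[1/N]$ is neither monogenic nor binary over $\O_F[1/N]$ whenever $F$ has bounded degree and $N|\Disc(F)|\le X^\delta$. For fields without a quadratic subfield, we find the typical exponent of the minimal index over all these rings. Over $\Z$ we also find it for the remaining quartic fields. The same method shows that almost all quintic fields are not binary.
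\end{abstract}
\maketitle

\section{Introduction}

Alp\"oge, Bhargava and Shnidman \cite{ABS}, building on their work on cubic fields \cite{ABS3}, showed that in each signature a positive proportion of quartic fields fail to be monogenic, or even binary, although no local obstruction is present. Here we show that almost all quartic fields fail to be binary. Moreover, the failure cannot be repaired by inverting primes or enlarging the ground field, even if these may depend on the quartic field and grow like a small power of its discriminant.

By a {\it base} we mean a ring $A=\O_F[1/N]$, with $F$ a number field and $N\ge1$. Its {\it degree} is $[F:\Q]$ and its {\it size} is $N|\Disc(F)|$. A finite flat $A$-algebra $R$ is {\it monogenic} if $R=A[\alpha]$ for some $\alpha$, and {\it binary} if $\Spec R$ has a closed immersion into $\P^1_A$. Monogenic algebras are binary. For $R=\O_K$ and $A=\Z$, being binary means being the invariant order of a binary form \cite{Wood}. We call $K$ monogenic or binary {\it over $A$} if $\O_K\otimes A$ is so.

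\begin{theorem}\label{main}
For every $e\ge1$ there is $\delta>0$ such that only $O(X^{1-\delta})$ quartic fields with $|\Disc(K)|\le X$ are monogenic or binary over some base of degree at most $e$ and size at most $X^\delta$.
\end{theorem}

\noindent There are $\asymp X$ quartic fields of each signature in this range \cite{B4}, and a positive proportion of them have no local obstruction to being monogenic \cite{ABS}. So $100\%$ of the unobstructed fields violate the integral Hasse principle, and they do so over all small bases at once. Taking $F=\Q$, we see that for almost all $K$, {\it every} finite index $[\O_K:\Z[\alpha]]$ has radical greater than $X^\delta$, and hence has a prime factor $\gg\log X$.

We can also measure the failure. Let $m_A(K)$ (resp.\ $b_A(K)$) be the least value of $[\O_K\otimes A:R]^{1/[F:\Q]}$ over monogenic (resp.\ binary) subalgebras $R$ of finite index. Call a quartic field {\it primitive} if it has no quadratic subfield.

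\begin{theorem}\label{sharp}
For every $e\ge1$ and $\eps>0$ there is $\delta>0$ such that all but $O(X^{1-\delta})$ primitive quartic fields with $|\Disc(K)|\le X$ satisfy
\[X^{1/2-\eps}\le m_A(K)\le X^{1/2+\eps}\quad\text{and}\quad b_A(K)\ge X^{1/4-\eps}\]
for every base $A$ of degree at most $e$ and size at most $X^\delta$.
\end{theorem}

A positive proportion of quartic fields are imprimitive \cite{CDO}, and these have other exponents. Put $\mu(K)=1/2$ if $K$ is primitive. Otherwise put $\mu(K)=3/4$ if $K$ is totally real or contains an imaginary quadratic field, and $\mu(K)=1$ in the remaining cases.

\begin{theorem}\label{all}
Let $\eps>0$. When ordered by absolute discriminant, $100\%$ of quartic fields satisfy
$|\Disc(K)|^{\mu(K)-\eps}\le m_\Z(K)\le|\Disc(K)|^{\mu(K)+\eps}$.
\end{theorem}

It is conjectured in \cite{ABS} that $100\%$ of fields of degree $n\ge4$ are not binary. Theorem~\ref{main} contains the case $n=4$, and the next theorem contains the case $n=5$.

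\begin{theorem}\label{quintic}
For every $e\ge1$ there is $\delta>0$ such that only $o(X)$ quintic $($resp.\ cubic$)$ fields with $|\Disc(K)|\le X$ are binary $($resp.\ monogenic$)$ over some base of degree at most $e$ and size at most $X^\delta$.
\end{theorem}

The largest possible size of $m_\Z(K)$ was studied by Thunder and Wolfskill \cite{TW}. Counting monogenic cubic rings is closely related to counting elliptic curves by discriminant. For that problem, Chan and Koymans \cite{CK} recently obtained an asymptotic formula under the $abc$ conjecture, and they record that no unconditional bound $o(X)$ was known.

Our $\delta$ is small, and we do not approach the order $X^{3/4}$ conjectured in \cite{BSW} for the number of monogenic quartic fields. Likewise, we place the least $N$ for which a typical primitive $K$ is monogenic over $\Z[1/N]$ between $X^\delta$ and $X^{1/2+\eps}$, but we do not determine its exponent.

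\subsection*{Geometric formulation}
Let $T$ be any scheme of finite type over $\Z$ with $T_\Q\ne\emptyset$. Then $T$ has a point with values in some base. Theorems~\ref{main} and~\ref{quintic} therefore show that, for $100\%$ of quartic and quintic fields, there is no closed immersion $\Spec\O_K\times T\hookrightarrow\P^1_T$ over $T$. Some finiteness hypothesis is needed: by Rumely's local--global principle \cite{Ru}, every $\O_K$ becomes monogenic over the ring of all algebraic integers.

\subsection*{Methods}
The argument of \cite{ABS} compares descents on Mordell curves. Ours is one of Diophantine approximation. Quartic rings are parametrized by integer points $a$ of an affine space, and a generator of small index is a very short vector for a twisted height depending on $a$. We divide the parameters into blocks of points that are close together at every place dividing $N\infty$.

If the solutions are very large, we construct an auxiliary polynomial that vanishes to high order at every exceptional point of a block, and a Wronskian bounds the number of these points. This is modelled on the Thue--Siegel method and on Bombieri's work on $G$-functions \cite{Bom}. If the solutions have polynomial size, we interpolate them, in the spirit of Bombieri--Pila \cite{BP}, to obtain a short vector of polynomials. The non-divergence argument of Kleinbock--Margulis \cite{KM} and Kleinbock--Tomanov \cite{KT} shows that few blocks carry such a vector. Baker's theory limits the number of ranges to be considered. Our use of twisted heights and semistability follows ideas of \cite{ES,FW}.

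\subsection*{Contents}
In \S\ref{prelim} we state a general theorem on short vectors in families, which is proved in \S\ref{aux}. In \S\ref{forms} we apply it to decomposable forms. Theorems~\ref{main} and~\ref{sharp} are proved in \S\S\ref{prim}--\ref{imprim}, Theorem~\ref{all} in \S\ref{dihedral}, and Theorem~\ref{quintic} in \S\ref{five}.

\section{Preliminaries on heights and families}\label{prelim}

Fix $e$. Throughout, $A=\O_F[1/N]$ has degree at most $e$, and $S$ is the set of places of $F$ dividing $N\infty$. Implied constants never depend on $F$, $N$, or the large parameters $H$ and $X$. There are $Y^{O(1)}$ bases of size at most $Y$ \cite{Sch}. Hence a power saving proved for each base of size at most $H^\delta$ holds for all such bases at once, after decreasing $\delta$. We therefore treat one base at a time. Note that $O(1)^{\#S}=H^{o(1)}$ when $N\le H$.

For each place $v$ above $p\le\infty$, fix a corresponding embedding $F\to\C_p$, where $\C_\infty=\C$. The symbol $\pr$ denotes a product over places in which the factor at $v$ has exponent $[F_v:\Q_p]/[F:\Q]$. When no range is shown, it is over $v\in S$. Vectors and matrices carry the maximum norm, and $\Ht(x)=\pr_{\text{all }v}|x|_v$. We use four standard results.

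\begin{itemize}
\item[(M)] \cite{BV} Let $\mathcal K_v\subset F_v^n$ be an $\O_v$-lattice for finite $v$, almost always $\O_v^n$, and a symmetric convex body for infinite $v$. Let $\mu_v^{n[F_v:\Q_p]}$ be its volume relative to the unit polydisc. Then some nonzero $y\in F^n$ lies in $\mathcal K_v$ for finite $v$ and in $\lambda\mathcal K_v$ for infinite $v$, where $\lambda\ll|\Disc(F)|^{1/2}/\pr_{\text{all }v}\mu_v$ uniformly in $n$. Also, $n'<n$ homogeneous linear equations of height at most $B$ have a nonzero solution in $F^n$ of height $\ll_n|\Disc(F)|^{1/2}B^{n'/(n-n')}$.
\item[(U)] \cite[Ch.~4]{EG} If $E$ is a number field of bounded degree, and $u$ and $1-u$ are units of $\O_E[1/M]$, then the logarithmic height of $u$ is at most $(2M|\Disc(E)|)^{O(1)}$.
\item[(W)] \cite{BD} If power series $\phi_1,\dots,\phi_n$ in characteristic zero are linearly independent over the constants, then $\det(\partial^{\nu_i}\phi_j)\neq0$ for some multi-indices with $|\nu_i|<n$.
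\item[(Z)] \cite{DKSS} The multiplicities of a nonzero polynomial of degree $D$ at the points of a grid $I^d$ sum to at most $D(\#I)^{d-1}$.
\end{itemize}

A {\it box} is a product $B=\prod_{p\mid N\infty}B_p$ of balls $B_p\subset\Q_p^d$ for the maximum norm. We write $|\phi|_{B_p}$ for the supremum of $|\phi|$ on the polydisc in $\C_p^d$ with the same centre and radius.

\begin{lemma}\label{good}
{\rm(a)} For each $k$ there is $\alpha>0$ as follows. If $\phi_v$ $(v\in S)$ are nonzero polynomials over $\C_p$ of degree at most $k$, then the proportion of $(t_p)\in B$ with $\pr|\phi_v(t_p)|\le\lambda\pr|\phi_v|_{B_p}$ is at most $O(1)^{\#S}\lambda^\alpha$.

{\rm(b)} For each nonzero $q\in\Z[u_1,\dots,u_d]$ there is $c$ as follows. If $N\le Z\le H^{1/(c+1)}$, then all but $O(H^d/Z)$ integer points $a\in[-H,H]^d$ satisfy
\[|q(a/H)|\ge Z^{-c}\quad\text{and}\quad\textstyle\prod_{p\mid N}|q(a)|_p\ge Z^{-c}.\]
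\end{lemma}

We call the points satisfying these two inequalities {\it regular} for $q$.

\begin{proof}
At a single place the proportion is $O(\lambda^{2\alpha})$, uniformly in $p$: factor into linear forms if $d=1$, and then induct on $d$. Thus $(|\phi_v|_{B_p}/|\phi_v|)^\alpha$ has bounded mean. Now (a) follows from H\"older's inequality over $v\mid p$, independence over $p$, and Markov's inequality.

The first inequality in (b) follows from the bound at $\infty$. If the second fails, then $q(a)$ is divisible by some $M\mid N^\infty$ with $Z^c\le M\le Z^{c+1}$. For a given $M$ this has density $\ll O(1)^{\omega(M)}M^{-2\alpha}$. The sum over $M$ is $\ll O(1)^{\omega(N)}Z^{-c\alpha}$, which suffices for large $c$.
\end{proof}

Let $F_0$ be a fixed number field contained in $F$; it will be $\Q$ except in \S\ref{dihedral}. Let $u=(u_1,\dots,u_d)$, and let $\M/F_0(u)$ be a finite Galois extension with group $\Gamma$ in which $F_0$ is algebraically closed. A {\it family} is a matrix $L\in\GL_r(\M)$ such that
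\begin{itemize}
\item the entries of $L$ are integral over $\Z[u]$, and each row is homogeneous in $u$;
\item $\gamma L=\rho(\gamma)L$ for a representation $\rho:\Gamma\to\GL_r(\Q)$.
\end{itemize}
The matrices $L^{-1}\partial^\nu L$ are $\Gamma$-invariant, so their entries lie in $F_0(u)$. Hence, for rational $a$ off a hypersurface, the power series $Y_a(z)=L(a)^{-1}L(a+z)$ has coefficients in $F_0$ and does not depend on the branch of $L$.

\begin{lemma}\label{local}
Let $\mathcal F$ be the $F_0$-span of finitely many elements of $\M$ that are integral over $\Z[u]$. There are $k_0$, $c_0>0$ and a nonzero $q\in\Z[u]$, with every $qL^{-1}\partial_iL$ polynomial, as follows. Let $t\in\Z_p^d$ and $\epsilon=|q(t)|_p$, or let $p=\infty$, $t\in[-1,1]^d$ and $\epsilon=c_0|q(t)|$. If $\epsilon>0$, then on every branch at $t$:
\begin{enumerate}
\item[(i)] the coefficients of degree $j$ of $Y_t^{\pm1}$ are at most $\epsilon^{-j}$, and $|\det L(t)|\ge\epsilon$;
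\item[(ii)] every $\phi\in\mathcal F\otimes_{F_0}\C_p$ has a Taylor coefficient of degree at most $k_0$ and absolute value at least $\epsilon\sup|\phi|$, the supremum being over all branches on the unit polydisc.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\M=F_0(u)(\theta)$, with $\theta$ integral over $\Z[u]$ and with minimal polynomial $P$. Choose a nonzero $q_0\in\Z[u]$ such that $q_0/P'(\theta)$, $q_0/\det L$ and the entries of $q_0L^{\pm1}$ lie in $\O_{F_0}[u,\theta]$. For finite $p$, Hensel's lemma shows that $\theta(t+q_0(t)^2z)$ has integral coefficients. This gives (i) if $q_0^4\mid q$. For $p=\infty$, we have $|L^{-1}\partial_iL|\ll1/|q(t)|$ within distance $\epsilon$ of $t$. So $|Y_t^{\pm1}-1|\le1$ there if $c_0$ is small, and Cauchy's inequality applies.

For (ii), take a basis $\phi_j$ of $\mathcal F$ consisting of integral elements. It stays independent over $\overline\Q$, so by (W) some matrix $(\partial^{\nu_i}\phi_j/\nu_i!)$ is invertible. Choose $q$ so that $q$ times its inverse is integral. This bounds the coordinates of $\phi$ in terms of its Taylor coefficients.
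\end{proof}

Put $H_\infty=H$, and $H_p=1$ for finite $p$. Let $\|\phi\|_v$ be the supremum of $|\phi(u)|_v$ over all branches and all $u\in\C_p^d$ with $|u|\le H_p$. Fix a finite set $\mathcal G\subset\GL_r(\Q)$. A {\it twist} is a tuple $g=(g_v)_{v\in S}$, where $g_v\in\GL_r(\C_p)$ is a diagonal matrix times an element of $\mathcal G$. For $x\in F^r$ and $w\in\wedge^kF[u]^r$, set
\[
\Ht_{g,a}(x)=\pr_{v\in S}|g_vL(a)x|_v\pr_{v\notin S}|x|_v,\qquad
\Ht_g(w)=\pr_{v\in S}\|g_vLw\|_v\pr_{v\notin S}\|w\|_v.
\]
Here matrices act on $w$ through $\wedge^k$, and the first height depends on a choice of branch at each $v\in S$. We call $w$ {\it decomposable} if it is nonzero and is a wedge of $k$ vectors over $F(u)$, where $1\le k\le r$.

The following theorem says that if a family has no short polynomial vectors, then few of its members have short vectors.

\begin{theorem}\label{short}
Fix $L$, $\mathcal G$ and $C\ge1$. There is $\delta>0$ such that, for any base of size at most $H^\delta$, only $O(H^{d-\delta})$ integer points $a\in[-H,H]^d$ admit a vector $x\in F^r$, a choice of branches, a twist $g$ and a number $Q\in[H^{1/C},\exp(H^C)]$ such that:
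\begin{enumerate}
\item the vectors $\rho(\gamma)L(a)x$, $\gamma\in\Gamma$, span $\overline\Q^r$;
\item $\prod_{v\in S}|g_v||g_v^{-1}|\le Q^C$ and $\pr|\det g_v|\le Q^C$;
\item $\Ht_{g,a}(x)\le1$, while $\Ht_g(w)\ge Q$ for every decomposable $w$.
\end{enumerate}
\end{theorem}

\section{Construction of auxiliary polynomials}\label{aux}

In this section we prove Theorem~\ref{short}. Call the points it counts {\it exceptional}. Let $Z=H^{\delta_0}$, where $\delta_0>0$ is chosen last. Assume that $H$ is large and that the base has size at most $Z$. We show that there are at most $H^{d+o(1)}/Z$ exceptional points.

Write $U\lesssim V$ if $U\le Z^{O(1)}V$, with exponent independent of $\delta_0$. For quantities indexed by $S$, write $U_v\lesssim V_v$ if $\prod_{v\in S}\max(1,U_v/V_v)\lesssim1$. Thus a factor $p^{O(1)}$ at each place is harmless. Put $N_D=\binom{D+d}{d}$.

\subsection*{Reduction to blocks}
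We first fix $Q$ and $g$. Choose $Q'=2^{2^j}$ with $Q^{1/8}<Q'\le Q^{1/4}$; there are $O(\log H)$ possible $j$. Scaling the $g_v$ by scalars $s_v$ with $\pr|s_v|=1$ changes neither height. By (2), and (3) with $k=r$, we may thus assume that the diagonal entries $s$ of all the $g_v$ satisfy $\sum|\log|s||\ll\log Q$. Round each entry down in absolute value to a power of a fixed $\pi_v\in\C_p$ with $Q'^{1/(2r\#S)}\le|\pi_v|\le Q'^{1/(r\#S)}$. The hypotheses persist with $Q'$ in place of $Q$ and a larger $C$. The exponents have total size $O(\#S)$, so only $O(1)^{\#S}=H^{o(1)}$ twists remain. We may therefore fix $Q$ and $g$.

Take $q$ from Lemma~\ref{local}, for a space $\mathcal F$ chosen separately in the two cases below, and discard the points that are not regular for $q$. For regular $a$, put $\epsilon_p=|q(a)|_p/p$ for $p\mid N$, and $\epsilon_\infty=Z^{-c-1}$. By Lemma~\ref{local} and homogeneity, $Y_a^{\pm1}$ is analytic and bounded on the polydisc of radius $\epsilon_pH_p$. Choose $c_p\ge1/\epsilon_p$, depending only on $g$, $H$ and $\epsilon_p$, that bounds $|g_vL||(g_vL)^{-1}|$ within this distance of $a$ for all $v\mid p$. We can arrange that $\prod_pc_p\le Q^{C_1}$, with $C_1\ge C$ independent of $\mathcal F$. Put
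\[\tau=\frac{\log H}{2C_1\log Q},\qquad b=\lceil1/\tau\rceil,\]
so that $\prod_pc_p^\tau\le H^{1/2}$. Let $0<\eta\le\tau$.

Embed $\Z^d$ diagonally in $\mathbb R^d\times\prod_{p\mid N}\Z_p^d$. Cover the regular points by disjoint boxes, called {\it cells}, whose radius at $p$ is at most $\epsilon_pc_p^{-\eta}H_p$ and within a factor $p$ of it (a factor $2$ if $p=\infty$). This is possible because $\epsilon_p$ is constant on such balls. On a cell we fix an analytic branch of $L$ at each $v\in S$, at the cost of a factor $|\Gamma|^{\#S}=H^{o(1)}$.

Let $W$ be the least positive integer with $|W|_p\le\epsilon_pc_p^{-\tau}$ for all $p\mid N$. Divide the cell into equal {\it blocks}, each a residue class modulo $W$ times a cube of side between $WZ$ and $2WZ$. It suffices to prove:
\begin{equation}\label{goal}
\begin{gathered}\text{all but a proportion $O(1/Z)$ of the blocks in a cell}\\ \text{contain $O(Z^{d-1})$ exceptional points.}\end{gathered}
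\end{equation}
On a block with an integer point $a_0$, write $u=a_0+Wz$, $G_v=g_vL(a_0)$ and $Y(z)=Y_{a_0}(Wz)$. Since $W\lesssim\prod_{p\mid N}c_p^\tau$,
\begin{equation}\label{radius}
Y^{\pm1}\text{ is bounded for }|z|_p\le c_p^\tau\ \ (p\mid N)\quad\text{and for }|z|_\infty\le Z^2c_\infty^\tau.
\end{equation}
Moreover $\pr|\det G_v|\gtrsim Q$, by Lemma~\ref{local}(i) and hypothesis (3) with $k=r$.

\subsection*{The case $Q>H^{C_2}$}
Here $C_2$ is a large constant. Take $\mathcal F=0$, $\eta=\tau$, and $D=K_0b$ with $K_0$ a large constant.

The norm $|G_vx|$ on $F_v^r$ is comparable to one given by a matrix over $F_v$. So there are $G_v'\in\GL_r(F_v)$ with $|G'_vx|\le|G_vx|\lesssim|G'_vx|$ on $F_v^r$. Then $|G_v'||G_v'^{-1}|\lesssim c_p$, and Hadamard's inequality gives $|\det G_v'|\gtrsim|\det G_v|$.

For a row vector $y\in F_v[z]^r$ of degree at most $D$, put $f_v=yY^{-1}G_v'^{-1}$. The map from $y$ to the coefficients of $f_v$ of degree at most $D$ is block triangular. Hence the set on which these are at most $1$ has $\mu_v=|\det G'_v|^{1/r}$, in the notation of (M). On this set the coefficients of $y$ are $\ll|G_v'|$, so all coefficients of $f_v$ are $\lesssim c_p$. Let $\mathcal K_v$ be the subset on which the coefficients of degree at most $D+b$ are at most $1$. This imposes $r(N_{D+b}-N_D)$ further inequalities, so the pigeonhole principle shows that $\mathcal K_v$ has
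\[\mu_v\gtrsim|\det G_v|^{1/r}c_p^{-(N_{D+b}/N_D-1)},\qquad\text{where }N_{D+b}/N_D\le(1+1/K_0)^d.\]

Let $y\in\mathcal K_v$. The terms of $f_v$ of degree above $D+b$ involve only terms of $Y^{-1}$ of degree above $b$, and by \eqref{radius} these gain a factor $c_p^{-\tau b}\le1/c_p$. Thus $\sup|f_v|\lesssim1$ on $|z|_p\le1$ for finite $v$, and $\sup|f_v|\le Z^{O(D)}$ on $|z|\le4Z$ for infinite $v$. We have $Z^D=Q^{O(K_0\delta_0)}$. Taking $K_0$ large and then $\delta_0$ small, (M) gives a nonzero $y\in F[z]^r$ with
\begin{equation}\label{small}
\pr_{v\in S}\sup|f_v|\pr_{v\notin S}\|y\|_v\le Q^{-1/(2r)}.
\end{equation}

Let $a=a_0+Wz_1$ be exceptional in the block, with vector $x$, and put
\[\Phi(z)=y(z)L(a_0+Wz)^{-1}L(a)x.\]
Its Taylor coefficients at $z_1$ lie in $F$. At $v\in S$ we have $\Phi=f_vG'_vY(z_1)x$, so they are $\ll\sup|f_v|\cdot|g_vL(a)x|_v$, with constant $1$ if $v$ is finite. At $v\notin S$, those of degree $j$ are at most $\|y\|_v|x|_v|q(a)|_v^{-j}$. By \eqref{small} and the product formula, $\Phi$ vanishes at $z_1$ to order at least some $j_0\asymp\log Q/\log H$. We choose $C_2$ so that $j_0\ge2r$. Also $\Phi\ne0$: otherwise, applying $\Gamma$ and using (1), we would get $y=0$.

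Let $\phi_1,\dots,\phi_k$ be a basis of the $\overline\Q$-span of the entries of $yL^{-1}$, and let $\mathcal W=\det(\partial^{\nu_i}\phi_j)\ne0$ be as in (W). Since $\Phi$ is a nonzero element of this span, $\mathcal W$ vanishes to order at least $j_0-r$ at $z_1$. Write $\partial^{\nu_i}(yL^{-1})=y_iL^{-1}$. Then $q^ry_i$ is a polynomial vector of degree at most $D+O(1)$. The matrix with rows $y_i$ equals $(\partial^{\nu_i}\phi_j)BL$ for a constant matrix $B$ of rank $k$. So it has a nonzero maximal minor, and this minor is $\mathcal W$ times a polynomial in the entries of $L$. Clearing denominators gives a nonzero polynomial of degree $O(j_0)$ with multiplicity at least $j_0/2$ at every exceptional point of the block. By (Z), every block satisfies the bound in \eqref{goal}.

\subsection*{The case $Q\le H^{C_2}$}
Now $b$ is bounded. Fix $D$ so large that $n'=r(N_D-N_{D-b})$ satisfies $0<C_1n'/(N_D-n')<1/(8r)$. Put $E=rDN_D$, and let $\mathcal F$ be spanned by the minors of $L$ times the monomials of degree at most $E$. Fix a constant $\eta\le1/(2C_1C_2)$ with $\eta k_0C_1\le1/2$.

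At each $v\in S$, let $L^\flat$ be the Taylor polynomial of $L$ of degree $\lceil2/\eta\rceil$ at the centre of the cell $B^0$. On the polydisc of the cell, $g_vL^\flat(g_vL)^{-1}=1+O(1/c_p)$, so $g_vL^\flat$ and $g_vL$ define comparable norms on all exterior powers. Lemma~\ref{local}(ii), Cauchy's inequality and hypothesis (3) give
\begin{equation}\label{root}
\pr_{v\in S}|g_vL^\flat w|_{B^0_p}\pr_{v\notin S}\|w\|_v\gtrsim Q\prod_pc_p^{-\eta k_0}\ge Q^{1/2}
\end{equation}
for decomposable $w$ of degree at most $E$.

\smallskip\noindent{\it Step 1: heights of spaces of polynomials.}
Let $\mathcal P$ be the space of column vectors $y\in F[u]^r$ of degree at most $D$, with its monomial basis. Put $Jy=(W^{|\nu|}\partial^\nu y/\nu!)_{|\nu|\le D}$, with the indices ordered by increasing $|\nu|$. For a subspace $\Lambda\subset\mathcal P$ with basis $y_1,\dots,y_n$, and for $t=(t_p)\in B^0$, define
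\[\psi_\Lambda(t)=Q^{-n/(3r)}\pr_{v\in S}\Big|\bigwedge_iJ(g_vL^\flat y_i)(t_p)\Big|_v\ \pr_{v\notin S}|y_1\wedge\dots\wedge y_n|_v,\]
the last wedge being taken in $\wedge^n\mathcal P$. For a box $B$, define $\psi_\Lambda(B)$ by using $|\cdot|_{B_p}$ at each $v\in S$. We claim that $\psi_\Lambda(B^0)\ge1$.

The $Jy_i$ are independent over $F(u)$. Choose an echelon basis of their span, and let $k_\nu$ be the number of its vectors whose first nonzero block has index $\nu$. The component of $\bigwedge_iJy_i$ in $\bigotimes_\nu\wedge^{k_\nu}F[u]^r$ is then a nonzero pure tensor. By Gauss's lemma it equals $\bigotimes_{k_\nu>0}w_\nu$, with each $w_\nu$ decomposable and polynomial of degree at most $E$. By Leibniz's rule, multiplication by $g_vL^\flat$ acts block triangularly on jets, with diagonal blocks $g_vL^\flat$. It therefore turns this component into $\bigotimes g_vL^\flat w_\nu$. Supremum norms of polynomials are multiplicative at finite places, and are so up to a constant at infinite places, since degrees are bounded. For $v\notin S$ we have $\prod\|w_\nu\|_v\le|y_1\wedge\dots\wedge y_n|_v$. There are at least $n/r$ factors, so \eqref{root} gives $\psi_\Lambda(B^0)\gtrsim Q^{n/(6r)}$. This proves the claim.

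\smallskip\noindent{\it Step 2: non-divergence.}
We run the argument of \cite[\S\S4--5]{KM} on a tree. Subdivide $B^0$ repeatedly, taking the places $p\mid N\infty$ in turn and dividing the radius at $p$ by $p$ (by $2$ at $\infty$). In one step $\psi_\Lambda(B)$ drops by a factor $\lesssim1$.

Follow a point $t$ down this tree, keeping a flag of subspaces that initially consists of $0$. At a box $B$, as long as some new $\Lambda$ is comparable under inclusion with all members of the flag and has $\psi_\Lambda(B)<1$, add one such $\Lambda$. The choice is to depend only on $B$. When $\Lambda$ is added we have $\psi_\Lambda(B)\gtrsim1$, because $\psi_\Lambda\ge1$ on the parent box. There are at most $\dim\mathcal P$ additions. Applying Lemma~\ref{good}(a) to each, we find that outside a proportion $\lesssim Q^{-\alpha/(8r)}$ of the cell, all members of the final flag satisfy $Q^{-1/(8r)}\le\psi_\Lambda(t)\le1$. This proportion is $O(1/Z)$ if $\delta_0$ is small.

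By continuity, any other subspace comparable with the final flag has $\psi_\Lambda(t)\ge1$. Given $y\ne0$, let $\Lambda$ be the largest member of the flag not containing $y$. Then $\Lambda+Fy$ is comparable with the flag. Outside the excluded set, we conclude that
\begin{equation}\label{nondiv}
\psi_{Fy}(t)\gg\psi_{\Lambda+Fy}(t)/\psi_\Lambda(t)\ge Q^{-1/(8r)}\quad\text{for all nonzero }y\in\mathcal P.
\end{equation}

\smallskip\noindent{\it Step 3: interpolation.}
If the exceptional points of a block lie on a hypersurface of degree at most $D$, there are $O(Z^{d-1})$ of them. Suppose they do not. Then there are exceptional points $z_1,\dots,z_{N_D}$, an integer $M\ne0$, and $P_j\in\Z[z]$ of degree at most $D$ with $P_j(z_j)=M$ and $P_j(z_i)=0$ for $i\ne j$. By Cramer's rule we can take $M$ and the coefficients of the $P_j$ to be $\lesssim1$.

By (M), we may scale the vectors $x_j$ so that $|x_j|_v\le1$ for $v\notin S$ and $|g_vL^\flat(z_j)x_j|_v\lesssim1$ for $v\in S$. Then $|x_j|_v\lesssim|G_v^{-1}|\ll c_p|\det G_v|^{-1/r}$. Asking that $y=\sum s_jP_jx_j$ have degree at most $D-b$ thus imposes $n'$ linear equations of height $\lesssim Q^{C_1}$. By (M) there is a solution $s\neq0$ with $\Ht(s)\lesssim Q^{1/(8r)}$. We have $y\ne0$, since $y(z_j)=s_jMx_j$.

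For $v\in S$, write $g_vL^\flat=G'+G''$, where $G'$ consists of the terms of degree at most $b$ in $z$. The bounds \eqref{radius} also hold for $L(a_0)^{-1}L^\flat$, so $G''$ has coefficients $\ll|G_v|/c_p$. As $y$ has coefficients $\lesssim|s|_v|G_v^{-1}|$, those of $G''y$ are $\lesssim|s|_v$. The polynomial $G'y$ has degree at most $D$ and values $\lesssim|s|_v$ at the $z_j$. By interpolation its coefficients are $\lesssim|s|_v$ as well. For $v\notin S$, the coefficients of $y$ are at most $|s|_v$.

Hence $\psi_{Fy}(t)\lesssim Q^{-1/(3r)}\Ht(s)\lesssim Q^{-5/(24r)}$ at every point $t$ of the block. The whole block therefore lies in the set excluded from \eqref{nondiv}. This proves \eqref{goal}, and with it Theorem~\ref{short}.\qed

\section{Decomposable form inequalities in families}\label{forms}

In this section $F_0=\Q$, the representation $\rho$ is absolutely irreducible, and $L$ is homogeneous of degree $\kappa$. Hypothesis (1) then holds whenever $L(a)x\ne0$.

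\begin{lemma}\label{stable}
Every decomposable $w\in\wedge^kF[u]^r$ satisfies $\Ht_g(w)\gg(H^\kappa\pr|\det g_v|^{1/r})^k$.
\end{lemma}

\begin{proof}
By Cauchy's inequality we may replace $w$ by its homogeneous part of top degree, which is again decomposable. Let $U_0$ be the $k$-plane defined by $Lw$. The function $U\mapsto\sum_\gamma\dim(U\cap\rho(\gamma)U_0)$ is supermodular. So there is a unique largest subspace maximizing its ratio to $\dim U$. That subspace is stable under $\rho$, and hence is the whole space. By Mumford's criterion \cite[Prop.~4.3]{GIT}, the tuple $(\rho(\gamma)U_0)_\gamma$ is semistable.

Thus $\Phi=I((\rho(\gamma)Lw)_\gamma)\ne0$ for some $I$ in a fixed finite list of homogeneous $\SL_r$-invariants with integer coefficients. Let $j$ be the total degree of $I$. We have
\[|\det g_v|^{kj/r}\|\Phi\|_v\ll\|g_vLw\|_v^j\quad(v\in S),\qquad\|\Phi\|_v\le\|w\|_v^j\quad(v\notin S),\]
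with constant $1$ at finite places. The norm of $\Phi$ is a nonzero homogeneous polynomial in $F[u]$ of degree at least $\kappa kj|\Gamma|$. The product formula for one of its coefficients gives $\pr_{\text{all }v}\|\Phi\|_v\ge H^{\kappa kj}$, and the lemma follows.
\end{proof}

Let $P=\ell_1\cdots\ell_m$ be a product of integral linear forms in $r$ variables that $\rho$ permutes up to sign. We assume that $P$ is {\it balanced}: for $0<k<r$, every $k$-dimensional space of forms contains fewer than $km/r$ of the $\ell_i$. (Compare the forms of finite type in \cite{Th}.) When $P(L(a)x)\ne0$, put
\[\Pi_a(x)=\pr_{v\notin S}\frac{|x|_v^m}{|P(L(a)x)|_v}=\pr_{v\in S}|P(L(a)x)|_v\pr_{v\notin S}|x|_v^m.\]
Since $L(a)$ is integral, every factor in the first product is at least $1$.

\begin{proposition}\label{decomp}
Given $\eps,C>0$, there is $\delta>0$ such that, for any base of size at most $H^\delta$, only $O(H^{d-\delta})$ integer points $a\in[-H,H]^d$ admit $x\in F^r$ with
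\[P(L(a)x)\ne0,\qquad\Pi_a(x)\le H^{\kappa m-\eps}\Ht(x)^{1/(2r)},\qquad\log\Ht(x)\le H^C.\]
\end{proposition}

\begin{proof}
We may assume that $a$ is regular for the norm of $\det L$, with $Z$ a small power of $H$. At each $v\in S$ choose $r$ of the forms successively, each time taking one outside the span of its predecessors that is smallest at $L(a)x$. Let $\lambda_{v1}\le\dots\le\lambda_{vr}$ be their absolute values. The span of the first $k<r$ of them contains $m_k\le(km-1)/r$ of the $\ell_i$. Hence, with $m_0=0$ and $m_r=m$,
\[|P(L(a)x)|_v\ge\prod_k\lambda_{vk}^{m_k-m_{k-1}}\ge(\lambda_{v1}\cdots\lambda_{vr})^{m/r}(\lambda_{vr}/\lambda_{v1})^{1/r}.\]
Put $\mathfrak a=\pr_{v\notin S}|x|_v$, $V=H^{-\kappa}\mathfrak a\pr(\lambda_{v1}\cdots\lambda_{vr})^{1/r}$ and $R=\pr\lambda_{vr}/\lambda_{v1}$. Then $\Pi_a(x)\ge H^{\kappa m}V^mR^{1/r}$. Regularity gives $\Ht(x)\lesssim VR$. Therefore
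\[V^{m-1/(2r)}R^{1/(2r)}\le H^{-\eps/2},\]
and so $H$ and $R$ are bounded by fixed powers of $Q=V^{-1/2}$. Also $1\le\Pi_a(x)\ll H^{\kappa m}V\Ht(x)^{m-1}$, so $\log Q\le H^{O(1)}$.

Let the rows of $g_v$ be the chosen forms, each divided by its value at $L(a)x$, and also by $\mathfrak a$ if $v$ is infinite. Then $\Ht_{g,a}(x)=1$ and $H^\kappa\pr|\det g_v|^{1/r}\asymp Q^2$. By Lemma~\ref{stable}, the hypotheses of Theorem~\ref{short} hold.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sharp}: primitive fields}\label{prim}

We recall the parametrizations of rings of rank $n=3,4,5$; see \cite{HCL3,HCL4} and \cite[\S2]{BH}. Let $d=4,12,40$ and $\kappa=1,2,5$, respectively. There is a ring over $\Z[u_1,\dots,u_d]$ with basis $1,\omega_1,\dots,\omega_{n-1}$, where the $\omega_i$ are homogeneous of degree $\kappa$, of which every $\O_K$ of degree $n$ is a specialization at some $a\in\Z^d$. Its geometric Galois group is $S_n$ \cite{WY}. If $\sigma_1,\dots,\sigma_n$ are its embeddings, then
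\[L=(\sigma_i\omega_j-\sigma_n\omega_j)_{i,j<n}\]
is a family, and $\rho$ is the standard representation. The product $P$ of the $\binom n2$ differences of conjugates is balanced, because $\binom{k+1}2<kn/2$ for $0<k<n-1$. We have $P(L(a)x)=\pm\sqrt\Delta\,f_K(x)$, where $\Delta=\Disc(K)$ and $f_K$ is the index form.

For $n=4$, the point $a$ is a pair of ternary quadratic forms with coefficients $a_{ij}$ and $b_{ij}$, taken up to $\GL_2(\Z)\times\GL_3(\Z)$. It also determines the cubic resolvent ring $\mathcal C$. This ring has discriminant $\Delta$ and receives the quadratic map $\varphi(\alpha)=\alpha_1\alpha_2+\alpha_3\alpha_4$ from $\O_K$. Its index form $f_{\mathcal C}$ is four times the determinant of the pencil. The resolvent rings give a second family on $\Z^{12}$, with $\Gamma=S_3$ and $\kappa=m=3$.

For a form $f$, put $\iota_f(x)=\pr_{v\notin S}|x|_v^{\deg f}/|f(x)|_v$.

\begin{lemma}\label{resolvent}
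For any quartic field $K$, there are $x\in F^3$ with $\iota_{f_K}(x)\le m_A(K)$ and $x'\in F^2$ with $\iota_{f_{\mathcal C}}(x')\le b_A(K)$.
\end{lemma}

\begin{proof}
For $x$, take the coordinates of an element of least index. Next let $R$ be a binary subalgebra of least index. Its generic fibre is cut out by a quartic form $\Phi$ over $F$, which we may assume to have leading coefficient $a_0\ne0$ and a root $\theta\in K\otimes F$. Let $x'$ be the class of $a_0\varphi(\theta)$ in $(\mathcal C/\Z)\otimes F$. The differences of its conjugates are $a_0(\theta_1-\theta_4)(\theta_2-\theta_3)$ and its analogues. So $x'$ is unchanged by substitutions in $\SL_2$, and $\Delta f_{\mathcal C}(x')^2=\Disc(\Phi)$.

At $v\notin S$, scale $\Phi$ to be primitive; this scales $x'$. After an unramified extension and a substitution in $\SL_2$, we may assume that $a_0$ is a unit. Then $R$ is locally generated by $\theta$, so $x'$ is integral and $f_{\mathcal C}(x')$ generates the index ideal of $R$ at $v$. Multiplying over $v\notin S$ gives the bound.
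\end{proof}

The next lemma is a variant of the cusp estimates of \cite{B4}.

\begin{lemma}\label{cusp}
For small $\eta>0$, all but $O(X^{1-\eta/7})$ primitive quartic fields with $|\Delta|\le X$ have a representative $a$ with $|a|\le X^{1/12+\eta}$.
\end{lemma}

\begin{proof}
By reduction theory, there are powers of two $\sigma>0$ and $p_1,p_2,p_3\ge1$, and a representative with
\[a_{ij}\ll w_{ij}:=\sigma\tau_i\tau_j,\qquad b_{ij}\ll p_1w_{ij},\qquad(\tau_1,\tau_2,\tau_3)=(1,p_2,p_2p_3),\]
where the product $X'$ of the twelve bounds is $\asymp|\Delta|$. Since $K$ is a field, $(a_{11},b_{11})\ne0$. Since $f_{\mathcal C}$ is irreducible, the first form is nonsingular. Hence $p_1w_{11},w_{13},w_{22}\gg1$. So all the bounds are $\gg1$ except perhaps $w_{11}$ and $w_{12}$, and these satisfy
\[w_{11}\gg(p_1p_2p_3)^{-1/2},\qquad w_{12}\gg(p_2p_3)^{-1/2}.\]
The region thus has $O(X'p_1^{1/2}p_2p_3)$ integer points. Unipotent integral substitutions give each field $\gg p_1p_2^2p_3^2$ representatives in a bounded dilate of it. These are distinct, because stabilizers are finite. So the region accounts for $O(X'(p_1p_2p_3)^{-1/2})$ fields. The regions with $p_1p_2p_3>X^{\eta/3}$ contribute $O(X^{1-\eta/7})$ in total. In the others, $|a|\ll X^{1/12+2\eta/3}$.
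\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Put $H=X^{1/12+\eta}$, and assume $\eps<1/4$. By Lemma~\ref{cusp} we may suppose that $|a|\le H$. The coefficients of $f_K$ have degree $6$ in $a$, and $\omega_1$ generates $K$. So $m_A(K)\le m_\Z(K)\ll X^{1/2+6\eta}$.

If $m_A(K)<X^{1/2-\eps}$, Lemma~\ref{resolvent} gives $x$ with $\Pi_a(x)\le X^{1-\eps}\le H^{12-\eps}$ in the first family. If $b_A(K)<X^{1/4-\eps}$, it gives $x$ with $\Pi_a(x)\le X^{3/4-\eps}\le H^{9-\eps}$ in the second. Note that $\kappa m$ is $12$ and $9$, respectively.

In either case, the rational primes below $S$ or below a nontrivial factor of $\Pi_a(x)$ have product $H^{O(1)}$. Away from them, all differences of conjugates of $x$ have absolute value $|x|_v$. So (U) applies to the ratios $(\alpha_i-\alpha_j)/(\alpha_i-\alpha_k)$ of these differences, and gives $\log\Ht(x)\le H^{O(1)}$.

Proposition~\ref{decomp} now leaves $O(H^{12-\delta})$ points $a$, with $\delta$ independent of $\eta$. Taking $\eta$ small proves Theorem~\ref{sharp}. It also proves Theorem~\ref{main} for primitive fields.
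\end{proof}

\section{Proof of Theorem \ref{main}: imprimitive fields}\label{imprim}

There are $|\Delta|^{o(1)}$ imprimitive quartic fields of discriminant $\Delta$. Indeed, there are $O(2^{\omega(\Delta)})$ possible quadratic subfields. By genus theory, each has $O(1)^{\omega(2\Delta)}$ quadratic extensions unramified outside $2\Delta\infty$. It therefore suffices to count discriminants.

The form $f_{\mathcal C}$ is now reducible, say $f_{\mathcal C}=x_2(cx_1^2+bx_1x_2+c'x_2^2)$. Then $\Delta=c^2a$ with $a=b^2-4cc'$. Only $O(X^{1-\eta})$ discriminants allow $|c|>X^\eta$, so assume $|c|\le X^\eta$, and replace $N$ by $2|c|N$. Suppose that $K$ is binary over $A$. By Lemma~\ref{resolvent} and completion of the square, there is a nonzero $x=(x_1,x_2)\in F^2$ with
\begin{equation}\label{pell}
|x_2|_v=|x|_v,\qquad|x_1^2-ax_2^2|_v=|x|_v^2\qquad(v\notin S).
\end{equation}
Since $\eta$ may be taken small, it suffices to show that \eqref{pell} is soluble for $O(H^{1-\delta})$ integers $|a|\le H=X$.

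We use the family $L={\rm diag}(1,\sqrt u)$ and the forms $\ell_0=2z_2$ and $\ell_\pm=z_1\pm z_2$. We may assume that $a$ is regular for $q=u$, so that $h=\pr|\sqrt a|_v$ satisfies $H^{1/4}\le h\le H^{1/2}$. Then $x_1\neq0$, since otherwise \eqref{pell} gives $h=1$. So hypothesis (1) holds.

For $v\in S$, let $\lambda_{v1}\le\lambda_{v2}$ be the two smallest absolute values of the three forms at $L(a)x$. The third is comparable to $\lambda_{v2}$, and equals it if $v$ is finite. Put $\mathfrak a=\pr_{v\notin S}|x|_v$ and $M_i=\mathfrak a\pr\lambda_{vi}$. By \eqref{pell} and the product formula,
\[\mathfrak a\pr|\ell_0(L(a)x)|_v=h,\qquad M_1M_2^2\asymp h,\qquad M_2\gg h.\]
Applying (U) to $\ell_+/\ell_0$ gives $\log M_2\le H^{O(1)}$. Define $g$ as in the proof of Proposition~\ref{decomp}, so that $\Ht_{g,a}(x)=1$. We check hypothesis (3).

If $k=2$, then $\Ht_g(w)\gg H^{1/2}/(M_1M_2)\gg M_2$. If $w=(w_1,w_2)$ with $w_2\ne0$, comparing the two branches gives $\|\ell(Lw)\|_v\gg\|\sqrt u\,w_2\|_v$ for each of the three forms, with constant $1$ if $v\nmid2\infty$. Hence $\Ht_g(w)\gg H^{1/2}/M_1\gg M_2^2$.

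Finally let $w=(w_1,0)$. Apart from the factor $\mathfrak a$, the norm $\|g_vLw\|_v$ is $\|w_1\|_v/\lambda_{v2}$ if $\ell_0$ was chosen first, and $\|w_1\|_v/\lambda_{v1}$ otherwise. In both cases it is comparable to $\|w_1\|_v|\ell_0(L(a)x)|_v/(\lambda_{v1}\lambda_{v2})$, with equality at finite places. So $\Ht_g(w)\gg h/(M_1M_2)\asymp M_2$.

Since $M_2/M_1\ll M_2^3$, Theorem~\ref{short} applies with $Q=M_2^{1/2}$. This completes the proof of Theorem~\ref{main}.\qed

\section{Proof of Theorem \ref{all}}\label{dihedral}

Theorem~\ref{sharp} covers the primitive fields. By \cite{CDO}, all but an arbitrarily small proportion of the others have Galois group $D_4$, have $|\Delta|\gg X$, and have their quadratic subfield $k$ in a fixed finite set. Fix $k$, write $'$ for its conjugation, and put $\omega=\sqrt{\Disc(k)}$ and $H=X^{1/2}$. Using fixed ideal class representatives and the units of $k$, we can write $K=k(\sqrt a)$ with $a\in\O_k\cong\Z^2$, $|a|\asymp|a'|\asymp H$, and $\O_k[\sqrt a]$ of bounded index in $\O_K$.

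For $c+b\sqrt a$ in this order, put
\[c-c'=x\omega,\quad\beta=b\sqrt a,\quad\beta'=b'\sqrt{a'},\quad\beta^2-\beta'^2=j\omega,\]
and let $n=|bb'|$ and $T=\max(|b|,|b'|)$. Here $x,j\in\Z$, and $j\ne0$ for $b\ne0$ because $K$ is not biquadratic. The index of this element is comparable to $I=n|G|$, where
\[G=\prod_{\pm,\pm}(x\omega\pm\beta\pm\beta')=(x^2\omega^2-\beta^2-\beta'^2)^2-4\beta^2\beta'^2\in\Z.\]
Thus $m_\Z(K)$ is comparable to the least nonzero value of $I$.

Taking $b=1$ and a suitable bounded $x$ gives $0<I\ll H^2$. If $\mu(K)=3/4$, we can choose signs so that $(\beta+\beta')/\omega$ is real. Taking $x$ within $O(1)$ of it gives $0<I\ll H^{3/2}$. These are the upper bounds.

For the lower bounds, put $\lambda=H^{-\eps}$. Call $b$ primitive if no rational prime divides it. For such $b$ and fixed $j$, the possible $a$ differ by elements of $\O_k\cap\Q b'^2$, and the nonzero ones have size $\gg T^2$. Hence the number of $a$ admitting a primitive $b$ of size $\asymp T$ with $0<|j|\le J$ is
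\begin{equation}\label{count}
\ll T^2J(H/T^2+1)=J(H+T^2).
\end{equation}
The conditions to which we apply this persist when $b$ is replaced by its primitive part.

If $k$ is real and $aa'<0$, then $G\ge4|\beta\beta'|^2\gg H^2$. If $k$ is real and $a$ is totally negative, then $G\ge j^2\omega^2$. In this case $0<I\le\lambda^2H^2$ forces $|b|\asymp|b'|$ and $1\le|j|\ll\lambda H/T$. By \eqref{count}, this occurs for $O(\lambda H^2)$ values of $a$. This settles the case $\mu(K)=1$.

Now let $\mu(K)=3/4$. By \eqref{count}, we may discard the $O(\lambda H^2)$ values of $a$ admitting $b$ with $T\ll H^{3/4}$ and $0<|j|\le\lambda HT^{-3/4}$. Suppose $0<I\le\lambda^2H^{3/2}$. Choose signs so that $\xi=|x\omega-\beta-\beta'|$ is the smallest factor of $|G|$, and put $\zeta=|\beta+\beta'|$. The other factors are at least $|\beta|$, $|\beta'|$ and $\zeta$, so $I\gg Hn^2\xi\zeta$.

Either $\zeta\gg TH^{1/2}$, or $|b|\asymp|b'|$. In the second case $T^2\asymp n\le I$, so $T\ll H^{3/4}$ and $\zeta=|j\omega|/|\beta-\beta'|\gg\lambda H^{1/2}T^{-7/4}$. In both cases $n\zeta\gg\lambda H^{1/2}T^{1/4}$, whence
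\[\xi\ll\xi_0:=\lambda/(nT^{1/4}).\]
In particular $\xi\ne\zeta$, so $x\ne0$. Applying (U) as in \S\ref{prim} gives $\log T\le H^{O(1)}$.

We apply Theorem~\ref{short} with $F=F_0=k$, $N=1$, the family $L={\rm diag}(1,\sqrt a,\sqrt{a'})$ in the two coordinates of $a$, and the vector $(x\omega,b,b')$. Hypothesis (1) holds. At each infinite place $v$, choose the branch on which $|z_0-z_1-z_2|=\xi$. Let $g_v$ be a small constant times
\[(z_0,z_1,z_2)\mapsto\Big(\frac{z_0-z_1-z_2}{\xi_0},\ \frac{z_1}{H^{1/2}|b|_v},\ \frac{z_2}{H^{1/2}|b'|_v}\Big).\]

The group $\Gamma=\{\pm1\}^2$ acts by distinct characters on the coordinates of each exterior power. Averaging over branches therefore isolates any nonzero coordinate of $w$. Let $s$ be the lexicographically leading coefficient of that coordinate. Inspecting the minors of $g_v$ that use its first row gives $\|g_vLw\|_v\gg|s|_v/(\xi_0|b_0|_v)$, where $b_0\in\{1,b,b',bb'\}$ depends only on the coordinate. By the product formula, $\Ht_g(w)\gg1/(\xi_0n)=H^\eps T^{1/4}$. So the hypotheses hold with $Q=H^{\eps/2}T^{1/8}$, and only $O(H^{2-\delta})$ values of $a$ remain.\qed

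\section{Proof of Theorem \ref{quintic}}\label{five}

Almost all cubic and quintic fields have Galois group $S_n$. The number of irreducible orbits is asymptotic to the volume of a fundamental domain, and the same holds in its bounded parts; see \cite[\S3]{BH}. Hence all but $o(X)$ fields have a representative with $|a|\le H=X^{1/d}\log X$. A cubic field that is monogenic over $A$ gives $\Pi_a(x)\le X^{1/2}\le H^2$, while $\kappa m=3$. The cubic case thus follows as in \S\ref{prim}.

Let $n=5$. Let $\omega_1^*,\dots,\omega_4^*$ be the elements of trace zero in the basis dual to $1,\omega_1,\dots,\omega_4$ under the trace. For $x=\sum_{k<l}x_{kl}\,\omega_k^*\wedge\omega_l^*$, put
\[z_{ij}=\Delta^2\sum_{k<l}x_{kl}(\sigma_i\omega_k^*\,\sigma_j\omega_l^*-\sigma_j\omega_k^*\,\sigma_i\omega_l^*).\]
The matrix $(z_{ij})$ is alternating with zero row sums. The map $x\mapsto(z_{ij})_{i<j\le4}$ is a family with $r=6$ and $\kappa=70$. Its representation is the exterior square of the standard one, which is absolutely irreducible.

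The product $P=\prod_{i<j}z_{ij}$ of $m=10$ forms is balanced. Indeed, identify the forms with the edges of the complete graph on five vertices. If a set of forms has rank $6-j$, then the remaining edges form a graph with cycle space of dimension $j$. For $j=1,\dots,5$, such a graph has at least $3,5,6,8,9$ edges, and each of these numbers exceeds $10j/6$.

Suppose that $K$ is binary over $A$, with quintic form $\Phi$ over $F$ and root $\theta$. Put $\eta_i=\theta^i/\Phi'(\theta)$, which has trace zero for $0\le i\le3$, and take $x=\eta_0\wedge\eta_3-3\eta_1\wedge\eta_2$. Then
\begin{equation}\label{cone}
z_{ij}=\frac{\Delta^2(\theta_j-\theta_i)^3}{\Phi'(\theta_i)\Phi'(\theta_j)},\qquad P(z)^2=\Delta^{40}\Disc(\Phi)^{-5}.
\end{equation}
These expressions are unchanged by substitutions in $\SL_2$. At $v\notin S$ we may therefore assume, as in Lemma~\ref{resolvent}, that $\Phi$ is integral with unit leading coefficient. Then $|\Disc(\Phi)|_v=|\Delta|_v$, and $|x|_v\le1$ by Euler's description of the inverse different. Hence
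\[\Pi_a(x)\le|\Delta|^{35/2}\le H^{700}=H^{\kappa m}.\]
Up to sign, the ratios of the $z_{ij}$ are products of cross-ratios of the $\theta_i$. These cross-ratios are units away from $N\Delta$, so (U) gives $\log\Ht(x)\le H^{O(1)}$. By Proposition~\ref{decomp}, we have $\Ht(x)\le H^{12\eps}$ apart from $O(H^{40-\delta})$ points $a$.

There are $H^{O(\eps)}$ points $x\in\P^5(F)$ of such height, and ours has nonzero Pfaffian. Fix one. By \eqref{cone}, $L(a)x$ lies on a fixed cone of dimension at most $4$, since $z$ is, up to a scalar, a homogeneous function of the differences of the $\theta_i$. On the other hand, as $a$ varies over $\C^{40}$, the $\omega_i$ run through all bases of $\C^5/\C$ up to scaling \cite[\S2]{BH}. As $\GL_4(\C)$ is transitive on bivectors with nonzero Pfaffian, the points $L(a)x$ are dense in $\P^5$. So $a$ lies on a hypersurface of bounded degree depending on $x$, and there are $O(H^{39})$ such $a$. For small $\eps$, the total $O(H^{40-\delta}+H^{39+O(\eps)})$ is $o(X)$.\qed

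\end{document}
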